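\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ty}[2]{\tfrac{1}{#1}(#2)}

\title[Quotients of Abelian Threefolds]{Unirationality of Rationally Connected Quotients of Abelian Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

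\begin{document}

\begin{abstract}
Let $G$ be a finite group acting on a complex Abelian threefold $A$. We prove that $A/G$ is unirational if and only if it is rationally connected. Ueno and Campana asked about unirationality for one such quotient, and this answers their question for all of them. The proof reduces an arbitrary action to two kinds of fibrations and eight cyclic quotients, which we treat by explicit equations. We also construct a rationally connected quotient of an Abelian threefold which is not stably rational. A second example, in dimension four, is $\Q$-Fano and answers a question of Shibata.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ueno's Question for the Quotient \boldmath{$A/G$}}

Every unirational variety is rationally connected, and whether the converse holds is one of the basic problems of birational geometry. For complex surfaces, both properties are equivalent to rationality. The difficulty begins in dimension three.\footnote{The preprint \cite{Mag} announces the converse in characteristic zero. We have not verified that claim, and nothing here depends on it.}

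A classical test case is due to Ueno \cite[Ex.\ 16.15]{Ueno}. Let $E_i$ and $E_\omega$ be the elliptic curves with automorphism groups $\mu_4$ and $\mu_6$. Ueno asked in 1975 whether the threefold $E_i^3/\mu_4$ is unirational. Campana \cite{Cam} showed that it is rationally connected, and proposed it as an example on which to compare the two notions. Catanese, Oguiso and Truong \cite{COT} then proved it unirational, and Colliot-Th\'el\`ene \cite{CT} proved it rational. The threefold $E_\omega^3/\mu_6$ is rational by Oguiso and Truong \cite{OT}. Its analogues in higher dimension are studied in \cite{COV,Mel}.

These examples belong to a much larger class. Let $A$ be a complex Abelian variety and $G$ a finite group of automorphisms of $A$, not required to fix the origin. Koll\'ar and Larsen \cite{KL} determined when $A/G$ is uniruled and when it is rationally connected. Their argument does not parametrize $A/G$, so Ueno's question arises for every rationally connected quotient. Our main result settles it in dimension three.

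\begin{thm}\label{thm:main}
Let $G$ be a finite group acting on a complex Abelian threefold $A$. If $A/G$ is rationally connected, then it is unirational.
\end{thm}

\subsection{Eight Cyclic Quotients}

We do not classify the groups $G$. Instead, we use the fact that $A/G$ is dominated by the quotient by any subgroup. Say that a linear map has \emph{type} $\ty{d}{a_1,\dots,a_n}$ if its eigenvalues different from $1$ are the numbers $\exp(2\pi i a_j/d)$. We will see that a rationally connected $A/G$ is dominated either by a simple isotrivial fibration, or by one of the following threefolds.

\begin{prop}\label{prop:eight}
Let $g$ be an automorphism of an Abelian threefold $A$ which has finite order, fixes the origin, and has one of the types in Table \ref{tab:eight}. Then $A/\langle g\rangle$ is unirational.
\end{prop}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{||c|c|c|c||}
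\hline
No. & Type & $A$, up to isogeny & Fibration used\\
\hline\hline
1 & $\ty{6}{1,1,1}$ & $E_\omega^3$ & conics\\
2 & $\ty{4}{1,1,1}$ & $E_i^3$ & conics\\
3 & $\ty{12}{1,3,5}$ & $\Jac(y^2=x^7+x)$ & conics\\
4 & $\ty{6}{1,1,2}$ & $E_\omega^3$ & cubic surfaces\\
5 & $\ty{8}{1,2,3}$ & $\Jac(y^2=x^5+x)\times E_i$ & quartic double planes\\
6 & $\ty{7}{1,2,3}$ & $\Jac(y^2=x^8-4x)$ & cubic surfaces\\
7 & $\ty{9}{1,2,4}$ & $\Jac(y^3-x^3y+1=0)$ & quartic double planes\\
8 & $\ty{12}{1,2,5}$ & $\Jac(y^3=x^4+1)$ & conics\\
\hline
\end{tabular}
\medskip
\caption{The eight cyclic quotients.}
\label{tab:eight}
\end{table}

Nos.\ 1 and 2 are the two threefolds discussed above. Quotients of genus three Jacobians by automorphisms of these orders occur in the study of uniruled quotients of Jacobians, see Beauville \cite{Bea} and Serova \cite{Ser}. To our knowledge, unirationality is new for Nos.\ 3--8.

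\subsection{Failure of Rationality}

Since Nos.\ 1 and 2 are rational, one might hope to strengthen the conclusion of Theorem \ref{thm:main}. This is not possible.

\begin{thm}\label{thm:three}
There is an action of $G=(\Z/2)^5$ on a product $A$ of three elliptic curves such that $A/G$ is unirational but not stably rational.
\end{thm}

Shibata \cite[Question 5.4]{Shi} asked whether a finite quotient of an Abelian variety must be rational when it is $\Q$-Fano, that is, when its anticanonical class is ample. The answer is again negative.

\begin{thm}\label{thm:four}
For every elliptic curve $E$, there is an action of $G=(\Z/2)^8$ on $E^4$ such that $E^4/G$ is $\Q$-Fano but not stably rational.
\end{thm}

In both examples the obstruction is the unramified Brauer group, as in Artin and Mumford \cite{AM}. We produce unramified classes by the method of Colliot-Th\'el\`ene and Ojanguren \cite{CTO} in the first, and by that of Saltman \cite{Sal} and Bogomolov \cite{Bog} in the second.

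\begin{rmk}
Our proof of Theorem \ref{thm:main} is specific to dimension three, because it rests on the birational geometry of surfaces over $\C(t)$. The facts we need are collected in Appendix \ref{app}.
\end{rmk}

\section{Finite Group Actions on Abelian Varieties}

\subsection{Preliminaries}

Let $V$ be the universal cover of $A$, and let $\Gamma$ be the group of all affine maps of $V$ which lift an element of $G$. Then
\[X:=A/G=V/\Gamma .\]
We call a group arising in this way \emph{crystallographic}. Write $\Lambda\subset\Gamma$ for the lattice of translations, $\bar\gamma$ for the linear part of $\gamma\in\Gamma$, and $\bar\Gamma\subset\GL(V)$ for the finite group of linear parts.

A complex subspace $W\subset V$ is \emph{rational} if $\Lambda\cap W$ is a lattice in $W$. We fix a $\bar\Gamma$-invariant polarization of $V/\Lambda$. It gives an invariant Hermitian metric on $V$, for which the orthogonal complement of a rational subspace is rational. The \emph{support} of $\gamma$ is the rational subspace $W_\gamma=(\bar\gamma-1)V$. Its orthogonal complement is the fixed space of $\bar\gamma$.

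\begin{defn}
An element $\gamma\in\Gamma$ is \emph{exceptional} if it has a fixed point in $V$, and $\bar\gamma$ has type $\ty{d}{a_1,\dots,a_n}$ with $n\geq1$, all $a_j>0$, and $\sum a_j<d$. A \emph{reflection} is an element with a fixed point and one-dimensional support.
\end{defn}

Reflections are exceptional, and so are conjugates of exceptional elements.

\begin{thm}[{\cite[Thm.\ 2]{KL}}]\label{thm:KL}
The quotient $V/\Gamma$ is uniruled if and only if $\Gamma$ contains an exceptional element.
\end{thm}

\begin{cor}\label{cor:low}
Suppose that $\dim V\leq2$, that $\Gamma$ contains an exceptional element, and that $\bar\Gamma$ fixes no non-zero vector. Then $V/\Gamma$ is rational.
\end{cor}

\begin{proof}
A resolution of $V/\Gamma$ is uniruled. It has no non-zero holomorphic one-form, since such a form would pull back to an invariant linear form on $V$.
\end{proof}

Let $W$ be a rational subspace and $U=W^\perp$. The elements of $\Gamma$ whose linear part preserves $W$ form a subgroup of finite index, which acts on $V=W\times U$ by pairs of affine maps. We denote the kernel and the image of its action on $U$ by $\Gamma_W$ and $\Delta_W$. These are crystallographic groups on $W$ and $U$ respectively. Put
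\[Y_W=W/\Gamma_W,\qquad B_W=U/(\Lambda\cap U).\]
An element with a fixed point and with support in $W$ belongs to $\Gamma_W$. So by Corollary \ref{cor:low}, $Y_W$ is rational whenever $\dim W\leq 2$ and $W$ is spanned by supports of exceptional elements.

\begin{lemma}\label{lem:product}
A finite subgroup $H\subset\Delta_W$ acts on $Y_W$, acts faithfully on $B_W$, and there is a finite surjective morphism $(Y_W\times B_W)/H\to X$.
\end{lemma}

\begin{proof}
The preimage $\widetilde H\subset\Gamma$ of $H$ normalizes $\Gamma_W$ and $\Lambda\cap U$, which gives the two actions. Being finite, $H$ contains no non-trivial translation, so it acts faithfully on $B_W$. The group $\widetilde H\cdot(\Lambda\cap U)$ has finite index in $\Gamma$, and its quotient by the normal subgroup $\Gamma_W\times(\Lambda\cap U)$ is $H$.
\end{proof}

\subsection{Types of Exceptional Elements}

Eigenvalues of exceptional elements are analyzed in all dimensions in \cite{KL}. We need the following short list.

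\begin{lemma}\label{lem:types}
Let $\dim V=3$ and let $g\in\Gamma$ be exceptional. Then some power of $g$ is a reflection, or has a type in Table \ref{tab:eight}, or has one of the types
\begin{equation}\label{eq:four}
\ty{3}{1,1},\qquad \ty{4}{1,1},\qquad \ty{5}{1,2},\qquad \ty{8}{1,3}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Lambda\otimes\C=V\oplus\overline V$, the eigenvalues of $\bar g$ together with their complex conjugates include each primitive $d$th root of unity equally often. Hence the eigenvalues different from $1$ consist of \emph{single} eigenvalues of order $2$, $3$, $4$ or $6$, and at most one \emph{block}. A block contains one member of each conjugate pair of primitive $d$th roots, where $d\in\{5,8,10,12\}$ or $d\in\{7,9,14,18\}$.

Suppose that no power of $g$ is a reflection. Then the order of each single eigenvalue divides the least common multiple of the orders of the other eigenvalues. Table \ref{tab:all} lists all possibilities with this property and with $\sum a_j<d$. Each entry without a bracket is in Table \ref{tab:eight} or in \eqref{eq:four}. For an entry followed by $[k]$, this is true of the $k$th power.
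\end{proof}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{||l|l||}
\hline
Two singles & $\ty{3}{1,1}$, \ $\ty{4}{1,1}$, \ $\ty{6}{1,1}\,[2]$\\
\hline
Three singles & $\ty{4}{1,1,1}$, \ $\ty{6}{1,1,1}$, \ $\ty{6}{1,1,2}$, \ $\ty{6}{1,1,3}\,[2]$\\
\hline
Block of two & $\ty{5}{1,2}$, \ $\ty{5}{1,3}\,[2]$, \ $\ty{8}{1,3}$, \ $\ty{8}{1,5}\,[2]$,\\
& $\ty{10}{1,3}\,[4]$, \ $\ty{10}{1,7}\,[2]$, \ $\ty{12}{1,5}\,[3]$, \ $\ty{12}{1,7}\,[4]$\\
\hline
Block and single & $\ty{8}{1,2,3}$, \ $\ty{10}{1,3,5}\,[4]$, \ $\ty{12}{1,2,5}$, \ $\ty{12}{1,3,5}$,\\
& $\ty{12}{1,4,5}\,[3]$, \ $\ty{12}{1,2,7}\,[2]$, \ $\ty{12}{1,3,7}\,[4]$\\
\hline
Block of three & $\ty{7}{1,2,3}$, \ $\ty{9}{1,2,4}$, \ $\ty{9}{1,2,5}\,[2]$, \ $\ty{14}{1,3,5}\,[6]$,\\
& $\ty{14}{1,3,9}\,[2]$, \ $\ty{18}{1,5,7}\,[8]$, \ $\ty{18}{1,5,11}\,[4]$\\
\hline
\end{tabular}
\medskip
\caption{Exceptional types having no reflection as a power.}
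\label{tab:all}
\end{table}

\section{Fibred Quotients}\label{sec:fibred}

In this section we give two criteria for the unirationality of $X=V/\Gamma$ when $\dim V=3$. In each, we choose the group $H$ of Lemma \ref{lem:product} so small that the resulting fibration can be controlled.

The first proof follows a principle from the classification of Cremona transformations of prime order \cite{BB,dF}, namely that such a transformation is governed by the curves it fixes. A Lefschetz number will be enough for us.

\begin{prop}\label{prop:plane}
Let $W$ be a rational plane such that $Y_W$ is rational. If some element of $\bar\Gamma$ preserves the line $W^\perp$ and acts non-trivially on it, then $X$ is unirational.
\end{prop}

\begin{proof}
The group $\Delta_W$ contains a rotation of order $2$, $3$, $4$ or $6$, hence a subgroup $H=\langle\theta\rangle$ of prime order $p\in\{2,3\}$. We have $B_W/H\cong\P^1$. By Lemma \ref{lem:product}, it suffices to treat $(Y_W\times B_W)/H$. This is rational if $\theta$ acts trivially on $Y_W$, so assume it does not.

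A curve in $Y_W$ fixed pointwise by $\theta$ is the image of a curve in the Abelian surface $W/(\Lambda\cap W)$ fixed pointwise by one of the finitely many lifts of $\theta$. The latter is an elliptic curve. So the former has geometric genus at most one.

Take an equivariant resolution of $Y_W$, and contract $H$-invariant disjoint unions of $(-1)$-curves for as long as possible. Call the result $S$. Since $Y_W$ has quotient singularities, all exceptional curves involved are rational. Therefore $S^\theta$ is a disjoint union of points and smooth curves of genus at most one, and its Euler characteristic is non-negative. Let $\rho$ and $r$ be the ranks of $\Pic(S)$ and $\Pic(S)^H$. The Lefschetz formula gives
\[0\leq 2+r-\frac{\rho-r}{p-1}.\]

By \cite{Isk} (see also \cite[Thm.\ 3.8]{DI}), either $r=1$, or $r=2$ and $S$ is an $H$-equivariant conic bundle. If $p=2$ we get $\rho\leq6$. If $p=3$ and $r=1$ we get $\rho\leq7$. If $p=3$ and $r=2$, then $H$ cannot exchange the two components of a singular fibre, so the orbit of a component could be contracted. There are thus no singular fibres, and $\rho=2$. In all cases
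\[K_S^2=10-\rho\geq3.\]
The generic fibre of $(S\times B_W)/H\to\P^1$ is a form of $S$ over $\C(t)$. It is unirational by Proposition \ref{prop:surfaces}.
\end{proof}

\begin{prop}\label{prop:line}
Let $W$ be the support of a reflection. If the surface $W^\perp/\Delta_W$ is rationally connected, then $X$ is unirational.
\end{prop}

\begin{proof}
Write $U=W^\perp$, $\Delta=\Delta_W$ and $B=B_W$. We claim that one of the following holds.
\begin{enumerate}
\item[(a)] There is a finite subgroup $H\subset\Delta$ with cyclic Sylow $2$-subgroup such that $B/H$ is rational.
\item[(b)] There is a reflection $r\in\Delta$, and an element of $\bar\Delta$ which preserves $W_r$ and acts non-trivially on $U/W_r$.
\end{enumerate}
By Theorem \ref{thm:KL}, $\Delta$ has an exceptional element. If some exceptional element has support $U$, the group it generates satisfies (a), by Corollary \ref{cor:low}. So suppose that all exceptional elements are reflections. If they share one support $\ell$, then $\ell$ is $\bar\Delta$-invariant and $U/\Delta$ maps onto the curve $(U/\ell)/\Delta$. This curve is rational, which gives (b).

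Otherwise take two reflections with different supports. Their lines of fixed points are not parallel, so they meet, and the two reflections generate a finite group $H$. Again $B/H$ is rational. A non-cyclic finite $2$-subgroup of $\GL_2(\C)$ contains $-1$: if it is commutative it contains all three diagonal involutions, and otherwise its centre consists of scalars. So either $H$ satisfies (a), or $-1\in\bar\Delta$ and (b) holds. This proves the claim.

In case (a), we have $Y_W\cong\P^1$, and the generic fibre of $(Y_W\times B)/H\to B/H$ is a conic. A Sylow $2$-subgroup $H_2$ has a fixed point on $\P^1$. The conic therefore has a point over $\C(B)^{H_2}$, which has odd degree over $\C(B)^H$. Hence it has a rational point, and $(Y_W\times B)/H$ is rational. Lemma \ref{lem:product} concludes this case.

In case (b), put $W'=W\oplus W_r$. The group $\Gamma_{W'}$ contains a reflection with support $W$ and a lift of $r$. Their linear parts have no common fixed vector in $W'$, so $Y_{W'}$ is rational by Corollary \ref{cor:low}. Proposition \ref{prop:plane} now applies to $W'$.
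\end{proof}

\begin{cor}\label{cor:invariant}
Suppose that $X$ is rationally connected, and that some $\bar\Gamma$-invariant subspace $0\neq W\neq V$ is spanned by supports of exceptional elements. Then $X$ is unirational.
\end{cor}

\begin{proof}
The variety $W^\perp/\Delta_W$ is an image of $X$, so it is rationally connected. Apply Proposition \ref{prop:plane} or \ref{prop:line}, according to the dimension of $W$.
\end{proof}

\section{Parametrization of the Cyclic Quotients}\label{sec:eight}

This section is devoted to the proof of Proposition \ref{prop:eight}. We first explain why a single model of each type suffices, and then go through Table \ref{tab:eight}.

\subsection{Reduction to Curves}\label{sub:curves}

For the types in Table \ref{tab:eight}, no eigenvalue of $g$ on $V$ is an eigenvalue on $\overline V$. Thus $V\subset H_1(A,\C)$ is a sum of full eigenspaces of $g$. Two pairs $(A,g)$ of the same type have isomorphic $\Q[g]$-modules $H_1(A,\Q)$, and any isomorphism between these respects the Hodge structures. The pairs are therefore equivariantly isogenous, and it is enough to treat one of them. We may replace $g$ by $g^{-1}$. We also need not specify an origin, since an automorphism without the eigenvalue $1$ has a fixed point.

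Most of our models arise as follows. Let $C_c\subset\A^2$ be a family of curves whose equation is weighted homogeneous in the coordinates and in $c$, where $c$ has weight $d$. Then $\mu_d\subset\C^*$ acts on $C_1$, and the type of the action is read off from the weights of the holomorphic one-forms. Suppose that $C_1$ is smooth of genus three, and let
\[Z=\{(\xi,c) : c\neq0,\ \xi\subset C_c\text{ a subscheme of length three}\}.\]
Then $Z/\C^*\cong\Sym^3(C_1)/\mu_d$ is birational to $\Jac(C_1)/\mu_d$. So it suffices to find a unirational threefold with a generically finite rational map to $Z/\C^*$.

\subsection{Nos.\ 1, 2 and 3}

We follow the computations of \cite{OT,COT}, which extend to No.\ 3. Consider
\[C_c:\ y^2=x^m+cx^\epsilon,\qquad (m,\epsilon)=(3,0),\ (3,1),\ (7,1).\]
Put $n=m-\epsilon$, and give $x,y,c$ the weights $2,m,2n$. The holomorphic forms $x^kdx/y$ have weight $-1$ if $m=3$, and weights $-5,-3,-1$ if $m=7$. In each case $C_1^3/\mu_{2n}$ dominates a quotient of the required type.

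The invariant field of $C_1^3$ is generated by $s=x_1^n$ and by $u_j=x_j/x_1$, $v_j=y_j/y_1$ for $j=2,3$. Indeed, adjoining $x_1$ and $y_1$ to these gives the whole function field, and has degree at most $2n$. We have
\[\frac{v_j^2}{u_j^\epsilon}-1=(u_j^n-1)\frac{s}{s+1}.\]
Eliminating $s$ leaves the smooth conic
\[(u_3^n-1)\Big(\frac{v_2^2}{u_2^\epsilon}-1\Big)=(u_2^n-1)\Big(\frac{v_3^2}{u_3^\epsilon}-1\Big)\]
over $\C(u_2,u_3)$. It has the point $v_j=u_j^{\epsilon/2}$ over the rational field $\C(\sqrt{u_2},\sqrt{u_3})$. Hence $C_1^3/\mu_{2n}$ is unirational.

\subsection{No.\ 4}

Let $A$ be the product of the curves
\[y_1^2=x_1^3+1,\qquad y_2^2=x_2^3+1,\qquad u^3+v^3=1.\]
Let $g$ multiply $x_1,x_2,u,v$ by $\omega=\exp(2\pi i/3)$, and $y_1,y_2$ by $-1$. Its eigenvalues on $dx_1/y_1$, $dx_2/y_2$, $du/v^2$ are $-\omega,-\omega,\omega^2$, so $g^{-1}$ has type $\ty{6}{1,1,2}$. By the same degree count as above, the invariant field is generated by $t=y_1/y_2$ and the ratios of $x_1,x_2,u,v$. It is the function field of the smooth cubic surface
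\[x_1^3-t^2x_2^3+(1-t^2)(u^3+v^3)=0\]
over $\C(t)$. Proposition \ref{prop:surfaces} applies.

\subsection{No.\ 5}

Here we use two curves,
\[C_c:\ y^2=x^5+cx,\qquad E_c:\ w^2=z^4+c,\]
where $x,y,z,w,c$ have weights $2,5,2,4,8$. The forms $dx/y$, $x\,dx/y$, $dz/w$ have weights $-3,-1,-2$. So we must treat $(\Sym^2C_1\times E_1)/\mu_8$. As in Section \ref{sub:curves}, this is the quotient by $\C^*$ of the family $\Sym^2C_c\times E_c$ over $c\neq0$.

We describe divisors by Mumford's coordinates \cite{Mum}. Given $t$ and $v$, put
\[e=\frac{v^2-t^3}{1-2t},\qquad c=tv^2+2ev-t^4+3t^2e-e^2 .\]
Reducing $x^5+cx-(vx+e)^2$ modulo $x^2-tx+e$ gives zero, so $C_c$ contains the subscheme
\[\xi=\{x^2-tx+e=0,\ y=vx+e\}.\]
This defines a rational map from the threefold $w^2=z^4+c(t,v)$ to our quotient. It is generically injective. Indeed, $\xi$ determines $t$ and $v$, and the ratio of the two constant terms in its equations, which we have set equal to $1$, has weight one.

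Now $c(t,v)$ is a quartic in $v$ whose coefficients are regular at $t=0$. At $t=0$ we get the double plane
\[w^2=z^4-v^4+2v^3,\]
whose only singularity is of type $E_6$. Corollary \ref{cor:special} applies.

\subsection{No.\ 6}

Consider
\[C_c:\ z(\lambda^4-z)=c\lambda,\]
where $\lambda,z,c$ have weights $1,4,7$. With $y=2z-\lambda^4$ this is $y^2=\lambda^8-4c\lambda$, and the forms $\lambda^kd\lambda/y$ have weights $-3,-2,-1$. We produce divisors from the transfer matrix of the periodic Volterra lattice \cite{KvM,vMM},
\[N=\begin{pmatrix}x&-v_1\\1&0\end{pmatrix}\begin{pmatrix}x&-v_2\\1&0\end{pmatrix}\cdots\begin{pmatrix}x&-v_7\\1&0\end{pmatrix}.\]
Its determinant is $c=v_1\cdots v_7$, and its trace is $x^7-I_1x^5+I_2x^3-I_3x$. Here $I_k$ is the sum of all products of $k$ variables $v_j$ whose indices are distinct and pairwise non-adjacent modulo $7$. The diagonal entries of $N$ are odd in $x$, and the other two are even. The entry $N_{21}$ is monic of degree $6$ with constant term $-v_2v_4v_6$, and $N_{22}$ has leading term $-v_7x^5$.

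Put $\lambda=x^2$ and let $\xi=\{N_{21}=0,\ z=xN_{22}\}$, a subscheme of length three of the $(\lambda,z)$-plane. If $I_1=I_2=I_3=0$, then on $\xi$ we have
\[z(\lambda^4-z)-c\lambda=\lambda(N_{11}N_{22}-\det N)=\lambda N_{12}N_{21}=0,\]
so $\xi\subset C_c$. The construction is $\C^*$-equivariant when each $v_j$ has weight one.

If $c\neq0$, then $\xi$ determines the $v_j$. To see this, note that it determines the cubic $N_{21}$ in $\lambda$, and the class of $xN_{22}$ modulo $N_{21}$. Since $N_{21}(0)\neq0$, the polynomial $xN_{22}$ is the only member of its class of degree at most three in $\lambda$ which vanishes at $0$. This gives $v_7$. The continued fraction
\[-v_7\frac{N_{21}}{N_{22}}=x-v_6/(x-v_5/(x-v_4/(x-v_3/(x-v_2/x))))\]
gives $v_6,\dots,v_2$, and $I_1=0$ gives $v_1$.

It remains to find a unirational threefold in $\{I_1=I_2=I_3=0,\ v_7=1\}$ on which $c$ is not identically zero. Set $v_3=t$ and $\sigma=v_4+v_5+v_6$. Then
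\begin{align*}
I_1&=v_1+v_2+\sigma+t+1,\\
I_2&=(v_1+v_2)\sigma+tv_1+v_2+t(v_5+v_6+1)+v_4v_6+v_4+v_5,\\
I_3&=(v_1+v_2)v_4v_6+tv_1(v_5+v_6)+v_2(v_4+v_5)+tv_5 .
\end{align*}
For $t\neq1$, the equations $I_1=I_2=0$ express $v_1$ and $v_2$ as quadratic polynomials in $v_4,v_5,v_6$ whose sum is linear. So $I_3=0$ becomes a cubic surface over $\C(t)$. At $t=0$ it is
\[(v_4+v_5)^3+v_5v_6(2v_4+2v_5+v_6+1)=0 .\]
This is projectively equivalent to $x_0^3+x_1x_2x_3=0$, which has three singular points of type $A_2$. By Corollary \ref{cor:special} we obtain a unirational threefold. No $v_j$ vanishes identically on it, since each is a non-zero polynomial of degree at most two over $\C(t)$.

\subsection{No.\ 7}

Consider the smooth plane quartic
\[C_c:\ y^3-x^3y+c=0,\]
where $x,y,c$ have weights $2,3,9$. Its holomorphic forms are the products of $dx/(3y^2-x^3)$ with $1,x,y$, of weights $-4,-2,-1$. We use the matrix of a difference operator of period three, as in \cite{vMM}:
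\[M=\begin{pmatrix}b_1-x&a_3&1+d_2/y\\ y+d_3&b_2-x&a_1\\ a_2y&y+d_1&b_3-x\end{pmatrix}.\]
The variables $a_j,b_j,d_j$ have weights $1,2,3$. We have
\[\det M=\prod_j(b_j-x)+a_1a_2a_3\,y+\frac1y\prod_j(y+d_j)-\sum_ja_j(b_j-x)(y+d_j).\]
Write $\sigma_k$ for the elementary symmetric functions. Then $y\det M$ is the equation of $C_c$ with $c=\sigma_3(d)$, provided that
\begin{gather}
\sigma_1(a)=\sigma_1(b)=0,\quad \sigma_1(d)=\sum a_jb_j-\sigma_3(a),\quad \sum a_jd_j=\sigma_2(b),\label{eq:lin}\\
\sigma_2(d)-\sum a_jb_jd_j+\sigma_3(b)=0.\label{eq:quad}
\end{gather}

Let $\xi$ be defined by the $2\times2$ minors of the first two columns of $M$. The quadratic parts of these minors span all binary quadratic forms, so the minors have no common zero at infinity. Hence $\xi$ has length three by the Hilbert--Burch theorem, and $1,x,y$ is a basis of its coordinate ring. Expanding $y\det M$ along the last column shows that $\xi\subset C_c$.

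Since $1,x,y$ is a basis, $\xi$ determines the two minors
\[(b_1-x)(b_2-x)-a_3(y+d_3),\qquad (b_1-x)(y+d_1)-a_2a_3y .\]
If $a_3d_1\neq0$, their coefficients determine $a_3,d_1,b_1,a_2,b_2,d_3$ in turn, and \eqref{eq:lin} gives the other variables. So it suffices to find a unirational threefold of solutions with $a_1=1$ on which $a_3d_1d_2d_3$ is not identically zero.

Put $a=(1,t-1,-t)$, $b=(u+v,u-v,-2u)$ and $p=d_1+d_2$. Assign the degrees $1,1,2$ to $u,v,p$. For $t\neq2$, the equations \eqref{eq:lin} express each $d_j$ as a polynomial in $u,v,p$ of degree at most two. Then \eqref{eq:quad} has degree at most four. At $t=0$, with $Q=3u^2+v^2$, we find
\[d_1=\tfrac12(p-Q),\qquad d_2=\tfrac12(p+Q),\qquad d_3=2v-p,\]
and \eqref{eq:quad} becomes
\[(3p-2v)^2=4v^2+12u(u^2+3v^2)-3Q^2 .\]
In particular the coefficient of $p^2$ in \eqref{eq:quad} is non-zero at $t=0$, so completing the square gives a quartic double plane over $\C(t)$.

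The quartic on the right meets the line at infinity only in the two points $Q=0$. It is smooth there, because $u(u^2+3v^2)$ is prime to $Q$. It is therefore reduced, and is not a union of four lines. By Corollary \ref{cor:special} we obtain a unirational threefold. Each $d_j$ has degree exactly one in $p$, so it does not vanish identically on this threefold. Neither does $a_3=-t$.

\subsection{No.\ 8}

Consider
\[C_c:\ y^3=x^4+c,\]
where $x,y,c$ have weights $3,4,12$. The forms $dx/y^2$, $x\,dx/y^2$, $dx/y$ have weights $-5,-2,-1$. Take parameters $\alpha,\mu,p,\nu,s,\eta$ of weights $2,3,3,4,4,5$. Put $u=x-p$ and $v=y-s$, and define $\xi$ by
\begin{equation}\label{eq:rel}
u^2=-\mu u-\alpha v-\alpha\nu,\qquad uv=-\alpha\eta,\qquad v^2=\eta u-\nu v+\eta\mu .
\end{equation}
These equations are the minors of the matrix with rows $(u,-\alpha)$, $(v+\nu,u+\mu)$, $(\eta,v)$. As before, $\xi$ has length three, its coordinate ring has the basis $1,u,v$, and $\xi$ determines the six parameters. We set $\alpha=1$, which leaves only the action of $\pm1\in\C^*$. This action changes the signs of $\mu,p,\eta$.

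The scheme $\xi$ lies on some $C_c$ exactly when the coefficients of $u$ and $v$ in $y^3-x^4$ vanish. Write
\[t=p/\mu,\quad m=\mu^2,\quad \tau=3s-\nu,\quad a=6t^2-4t+1,\quad b=4t^3-6t^2+4t-1.\]
Reducing $y^3-x^4$ by \eqref{eq:rel}, the two conditions are
\begin{align*}
\eta(\tau-1)&=b\mu^3+(2-4t)\mu\nu,\\
\eta\mu&=\nu-am-\tfrac13(\nu^2-\nu\tau+\tau^2).
\end{align*}
For $\mu\neq0$ the second condition determines $\eta$, and the first becomes
\begin{equation}\label{eq:F}
bm^2+(2-4t)m\nu+(\tau-1)\Big(am-\nu+\tfrac13(\nu^2-\nu\tau+\tau^2)\Big)=0 .
\end{equation}
Thus the solutions $(t,\tau,m,\nu)$ of \eqref{eq:F} with $m\neq0$ correspond to distinct $\C^*$-orbits of pairs $(\xi,c)$, where for the moment we allow $c=0$.

Substitute
\[\tau=1-3k(bk+2-4t),\qquad m=k\nu+n .\]
The term in $\nu^2$ cancels, and the coefficient of $\nu$ is the non-zero polynomial
\[n(2bk+2-4t)+(\tau-1)\big(ak-1-\tfrac13\tau\big).\]
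Solving for $\nu$ gives a rational map from the $(t,k,n)$-space to the hypersurface \eqref{eq:F}. It is generically finite, because $t$ and $\tau$ leave at most two choices for $k$, and $n=m-k\nu$. Its image has dimension three. It is not contained in $m=0$, since $m$ does not divide the left side of \eqref{eq:F}.

Finally, $c$ does not vanish identically on the image. Indeed, the subschemes of length three of the reduced plane curve $C_0$ form a family of dimension three, so those with $\alpha\neq0$ form a family of $\C^*$-orbits of dimension at most two. We have obtained a generically finite map $\A^3\dashrightarrow Z/\C^*$. This was the last case of Proposition \ref{prop:eight}. \qed

\section{Unirationality and Stable Rationality}

We now prove the three theorems of the Introduction.

\subsection{Proof of Theorem \ref{thm:main}}

Let $X=V/\Gamma$ be rationally connected of dimension three. If an exceptional element $g\in\Gamma$ has a type in Table \ref{tab:eight}, then $X$ is dominated by $(V/\Lambda)/\langle g\rangle$, and Proposition \ref{prop:eight} applies. Otherwise, by Theorem \ref{thm:KL} and Lemma \ref{lem:types}, $\Gamma$ contains a reflection or an exceptional element with a type in \eqref{eq:four}. By Corollary \ref{cor:invariant}, we may assume that the supports of the conjugates of this element span $V$.

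\smallskip
\noindent\emph{Case 1: the element is a reflection.} Choose three reflections with independent supports. Their planes of fixed points have a common point, so they generate a finite group $H$, which we regard as a reflection group in $\GL(V)$. By Proposition \ref{prop:plane}, it suffices to find a plane $W$ spanned by the supports of two reflections of $H$, and an element of $H$ which preserves $W^\perp$ and acts non-trivially on it.

If $H$ is reducible, then $V$ is an orthogonal sum of an invariant plane and an invariant line, and each of the three supports lies in one of the summands. We take $W$ to be this plane. If $H$ contains a non-trivial scalar, any two of the three supports will do.

In the remaining case $H$ is irreducible with trivial centre. In the Shephard--Todd list \cite{ST}, the five primitive groups of rank three have non-trivial centre, and the centre of $G(m,p,3)$ has order $m\gcd(p,3)/p$. Hence $H=G(m,m,3)$ with $m\geq2$ prime to $3$. This group contains an element of type $\ty{m}{1,m-1}$. As it preserves a lattice, $m$ is $2$ or $4$. So $H$ contains $G(2,2,3)$. In the standard coordinates, we take the plane spanned by the roots $e_1\pm e_2$, and the element $\operatorname{diag}(1,-1,-1)$.

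\smallskip
\noindent\emph{Case 2: the element has a type in \eqref{eq:four}.} Choose two of its conjugates $g,h$ with $W_g\neq W_h$. Then $\ell=W_g\cap W_h$ is a rational line. An Abelian surface with complex multiplication by $\Q(\zeta_5)$ is simple, because this field has no imaginary quadratic subfield. This excludes the type $\ty{5}{1,2}$.

Put $(g_1,h_1)=(\bar g^4,\bar h^4)$ if the type is $\ty{8}{1,3}$, and $(g_1,h_1)=(\bar g,\bar h)$ otherwise. Then $g_1$ is a non-trivial scalar on $W_g$ and the identity on $L_g=W_g^\perp$, and similarly for $h_1$. Both preserve the plane $\ell^\perp=L_g\oplus L_h$. They act on it as reflections with fixed lines $L_g$ and $L_h$. Let $H\subset\GL(\ell^\perp)$ be the group they generate. By Proposition \ref{prop:plane}, it suffices to find an element of $H$ which preserves $L_g$ and acts non-trivially on it.

If $H$ is reducible, then $g_1$ and $h_1$ have the same two eigenlines in $\ell^\perp$, and $h_1$ is such an element. A non-trivial scalar in $H$ is also such an element. It remains to exclude the case that $H$ is irreducible and contains no non-trivial scalar. Then $H$ embeds in $\operatorname{PGL}_2(\C)$, has trivial centre, and has a faithful irreducible representation of degree two. So it is dihedral of order $2m$ with $m\geq3$ odd. Its reflections have order two, so $g$ and $h$ have type $\ty{8}{1,3}$.

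Now $\bar g+\bar g^3$ acts on $W_g$ as the scalar $\sqrt{-2}$, and likewise for $h$. Since $W_g+W_h=V$, this scalar preserves $\Lambda\otimes\Q$. Therefore
\[\bar\Gamma\subset\GL_3(F),\qquad F=\Q(\sqrt{-2}).\]
Cyclotomic polynomials of odd index are irreducible over $F$. A non-trivial element of odd order in $\bar\Gamma$ thus has eigenvalues $1,\omega,\omega^2$, and trace zero. Summing the trace over a subgroup of odd order shows that its order divides $3$. So a Sylow $2$-subgroup of $\bar\Gamma$ has index $1$ or $3$.

The action on its cosets gives a homomorphism $\bar\Gamma\to S_3$ whose kernel is a $2$-group. Since $\bar g$ and $\bar h$ have order $8$, the kernel contains $g_1$ and $h_1$. Hence $H$ is a $2$-group, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:three}}

Choose distinct numbers $e_1,\dots,e_4\in\C$, and put
\[a_1=(x-e_1)(x-e_2),\qquad a_2=(x-e_3)(x-e_4).\]
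Let $b_1,b_2$ be the same polynomials in a second variable $y$. The curve $E$ with function field $\C(x,\sqrt{a_1},\sqrt{a_2})$ has genus one by Riemann--Hurwitz. The group $H=(\Z/2)^4$ of sign changes acts on $E\times E$ with invariant field $K=\C(x,y)$.

Let $E_0$ be any elliptic curve. The translations by $E_0[2]$ act on $E_0/\pm1\cong\P^1$, in a suitable coordinate, by $z\mapsto\pm z^{\pm1}$. The functions $z+z^{-1}$ and $z-z^{-1}$ transform by two independent characters of $E_0[2]$. Let $H$ act on $E_0$ through $E_0[2]$, in such a way that these functions transform like $\sqrt{a_1b_1}$ and $\sqrt{a_2b_2}$. Then $G=\{\pm1\}\times H$ acts on $A=E_0\times E\times E$, where $-1$ acts on the first factor only. The quotient is unirational by Proposition \ref{prop:line}.

The function field $L$ of $A/G$ is generated over $K$ by
\[u=\frac{z+z^{-1}}{2\sqrt{a_1b_1}},\qquad v=\frac{z-z^{-1}}{2i\sqrt{a_2b_2}},\]
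which satisfy $a_1b_1u^2+a_2b_2v^2=1$. By Witt's theorem, the kernel of $\Br(K)\to\Br(L)$ is generated by the class of this conic. By Tsen's theorem $(a_1,a_2)=(b_1,b_2)=0$, so this class is
\[(a_1b_1,a_2b_2)=\beta+\beta',\qquad \beta=(a_1,b_2),\quad\beta'=(a_2,b_1).\]
The classes $\beta$ and $\beta'$ have non-trivial residues along $x=e_1$ and $x=e_3$ respectively. Hence $\beta$ is neither $0$ nor $\beta+\beta'$, and $\beta_L=\beta'_L$ is non-zero in $\Br(L)$.

Let $w$ be a discrete valuation of $L$, trivial on $\C$. The polynomials $a_1,a_2$ have even degree and no common root. So if $w$ is non-trivial on $\C(x)$, one of them is a square in the completion of $L$, and $\beta_L=\beta'_L$ splits there. The same holds if $w$ is non-trivial on $\C(y)$. Otherwise $a_1$ and $b_2$ are units. In each case the residue of $\beta_L$ vanishes. Thus $L$ has non-zero unramified Brauer group, and is not stably rational. \qed

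\subsection{Proof of Theorem \ref{thm:four}}

Let $H=\F_4^2$, and choose four pairwise non-proportional $\F_4$-linear forms $\lambda_j:H\to\F_4$. Any two of them have no common zero other than $0$. Identify $\F_4$ with $E[2]$, and let $h\in H$ translate the $j$th factor of $E^4$ by $\lambda_j(h)$. For $G=\{\pm1\}^4\times H$ we have
\[E^4/G=Y/H,\qquad Y=(\P^1)^4,\]
where $H$ acts on each factor of $Y$ through a Klein four-group. A non-zero element of $H$ acts non-trivially on at least three factors. So $Y\to Y/H$ is \'etale in codimension one, and $Y/H$ is $\Q$-Fano.

Put $L=\C(Y)$ and $K=L^H$, and consider
\[\iota:H^2(H,\C^*)\longrightarrow H^2(H,L^*)\subset\Br(K).\]
Its kernel is a quotient of $H^1(H,L^*/\C^*)$. The group of divisors on $Y$ is a permutation module, so it has no first cohomology, and $H^1(H,L^*/\C^*)$ is a quotient of $\Pic(Y)^H=\Z^4$. Since $H^2(H,\C^*)\cong(\Z/2)^6$, the map $\iota$ is non-zero.

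We show that its image is unramified. Let $w$ be a divisorial valuation of $L$, with inertia and decomposition groups $I\subset D\subset H$. If $I=0$, then $L/K$ is unramified at $w$, and the classes in question extend to the valuation ring in $K$. Otherwise take $0\neq h\in I$. The centre of $w$ on $Y$ is fixed pointwise by $h$. It therefore projects to a single point in each of three factors on which $h$ acts non-trivially, and $D$ fixes these three points.

A point of $\P^1$ has stabilizer of order at most two in the Klein four-group. So each $d\in D$ satisfies $\lambda_j(d)\in\{0,\lambda_j(h)\}$ for three values of $j$. Either $d$ or $d-h$ is then killed by two of the forms, so $D=\{0,h\}$. Over the completion of $K$, our classes come from $H^2(D,\C^*)=0$, and their residues vanish. Hence $K$ has non-zero unramified Brauer group, and is not stably rational. \qed

\appendix
\section{Rational Surfaces over $\C(t)$}\label{app}

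We collect here the known unirationality results used above. Throughout, $K=\C(t)$. If a surface over $K$ is $K$-unirational, then its function field is that of a unirational complex threefold.

\begin{prop}\label{prop:surfaces}
Let $S$ be a smooth projective geometrically rational surface over $K$ with $K_S^2\geq2$. Then $S$ is $K$-unirational.
\end{prop}

\begin{proof}
Contracting exceptional curves increases $K_S^2$, so we may assume that $S$ is minimal over $K$. By \cite{Isk}, it is then a del Pezzo surface, or a conic bundle over a curve of genus zero with $8-K_S^2\leq6$ singular geometric fibres. The set $S(K)$ is non-empty by \cite{GHS}, and hence Zariski dense by \cite[Thm.\ IV.6.10]{Kol}.

A del Pezzo surface of degree at least two, over a field of characteristic zero, is unirational once it has a rational point outside a certain proper closed subset. See \cite[Thm.\ 29.4]{Man}, and \cite{STV} for degree two. A conic bundle over $\P^1$ with at most seven singular geometric fibres is unirational once it has a rational point \cite{KM}.
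\end{proof}

\begin{cor}\label{cor:special}
Let $S$ be a surface over $K$ of one of the following forms, with coefficients regular at $t=0$.
\begin{enumerate}
\item A cubic surface whose specialization at $t=0$ has only du Val singularities.
\item A double plane $w^2=f(u,v)$ with $\deg f\leq 4$, such that at $t=0$ the projective quartic $f=0$ is reduced and is not a union of four concurrent lines.
\end{enumerate}
Then $S$ is geometrically integral and $K$-unirational.
\end{cor}

\begin{proof}
A reduced plane quartic other than four concurrent lines has only simple singularities. So in both cases the specialization has only du Val singularities. This condition is open in families, so it holds for $S$. The minimal resolution of $S$ is then a weak del Pezzo surface of degree three or two, and Proposition \ref{prop:surfaces} applies.
\end{proof}

\begin{thebibliography}{COV15}

\bibitem[AM72]{AM} M. Artin and D. Mumford. Some elementary examples of unirational varieties which are not rational. \emph{Proc. London Math. Soc.}, 25:75--95, 1972.

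\bibitem[BB00]{BB} L. Bayle and A. Beauville. Birational involutions of $\P^2$. \emph{Asian J. Math.}, 4:11--17, 2000.

\bibitem[Bea22]{Bea} A. Beauville. Quotients of Jacobians. arXiv:2207.00884, 2022.

\bibitem[Bog88]{Bog} F. Bogomolov. The Brauer group of quotient spaces by linear group actions. \emph{Math. USSR Izv.}, 30:455--485, 1988.

\bibitem[Cam11]{Cam} F. Campana. Remarks on an example of K. Ueno. In \emph{Classification of Algebraic Varieties}, pages 115--121. European Mathematical Society, 2011.

\bibitem[COT14]{COT} F. Catanese, K. Oguiso, and T. T. Truong. Unirationality of Ueno--Campana's threefold. \emph{Manuscripta Math.}, 145:399--406, 2014.

\bibitem[COV15]{COV} F. Catanese, K. Oguiso, and A. Verra. On the unirationality of higher dimensional Ueno-type manifolds. arXiv:1506.01925, 2015.

\bibitem[CT13]{CT} J.-L. Colliot-Th\'el\`ene. Rationalit\'e d'un fibr\'e en coniques. arXiv:1310.5402, 2013.

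\bibitem[CTO89]{CTO} J.-L. Colliot-Th\'el\`ene and M. Ojanguren. Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford. \emph{Invent. Math.}, 97:141--158, 1989.

\bibitem[dF04]{dF} T. de Fernex. On planar Cremona maps of prime order. \emph{Nagoya Math. J.}, 174:1--28, 2004.

\bibitem[DI09]{DI} I. Dolgachev and V. Iskovskikh. Finite subgroups of the plane Cremona group. In \emph{Algebra, Arithmetic, and Geometry, Vol.\ I}, Progr. Math. 269, pages 443--548. Birkh\"auser, 2009.

\bibitem[GHS03]{GHS} T. Graber, J. Harris, and J. Starr. Families of rationally connected varieties. \emph{J. Amer. Math. Soc.}, 16:57--67, 2003.

\bibitem[Isk80]{Isk} V. Iskovskikh. Minimal models of rational surfaces over arbitrary fields. \emph{Math. USSR Izv.}, 14:17--39, 1980.

\bibitem[KL09]{KL} J. Koll\'ar and M. Larsen. Quotients of Calabi--Yau varieties. In \emph{Algebra, Arithmetic, and Geometry, Vol.\ II}, Progr. Math. 270, pages 179--211. Birkh\"auser, 2009.

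\bibitem[KM17]{KM} J. Koll\'ar and M. Mella. Quadratic families of elliptic curves and unirationality of degree 1 conic bundles. \emph{Amer. J. Math.}, 139:915--936, 2017.

\bibitem[Kol96]{Kol} J. Koll\'ar. \emph{Rational Curves on Algebraic Varieties}. Springer, 1996.

\bibitem[KvM75]{KvM} M. Kac and P. van Moerbeke. On some periodic Toda lattices. \emph{Proc. Nat. Acad. Sci. USA}, 72:1627--1629, 1975.

\bibitem[Mag26]{Mag} S. Maguire. Unirationality is the same thing as rational connectedness in characteristic zero. arXiv:2608.03255, 2026.

\bibitem[Man86]{Man} Yu. Manin. \emph{Cubic Forms}. North-Holland, second edition, 1986.

\bibitem[Mel17]{Mel} A. Mellit. Rationality proofs by curve counting. Preprint, 2017.

\bibitem[Mum84]{Mum} D. Mumford. \emph{Tata Lectures on Theta II}. Progr. Math. 43. Birkh\"auser, 1984.

\bibitem[OT15]{OT} K. Oguiso and T. T. Truong. Explicit examples of rational and Calabi--Yau threefolds with primitive automorphisms of positive entropy. \emph{J. Math. Sci. Univ. Tokyo}, 22:361--385, 2015.

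\bibitem[Sal84]{Sal} D. Saltman. Noether's problem over an algebraically closed field. \emph{Invent. Math.}, 77:71--84, 1984.

\bibitem[Ser24]{Ser} R. Serova. Quotients of Jacobians. arXiv:2407.00860, 2024.

\bibitem[Shi21]{Shi} T. Shibata. Q-abelian and $\Q$-Fano finite quotients of abelian varieties. arXiv:2112.09826, 2021.

\bibitem[ST54]{ST} G. C. Shephard and J. A. Todd. Finite unitary reflection groups. \emph{Canad. J. Math.}, 6:274--304, 1954.

\bibitem[STV14]{STV} C. Salgado, D. Testa, and A. V\'arilly-Alvarado. On the unirationality of del Pezzo surfaces of degree 2. \emph{J. London Math. Soc.}, 90:121--139, 2014.

\bibitem[Uen75]{Ueno} K. Ueno. \emph{Classification Theory of Algebraic Varieties and Compact Complex Spaces}. Lecture Notes in Math. 439. Springer, 1975.

\bibitem[vMM79]{vMM} P. van Moerbeke and D. Mumford. The spectrum of difference operators and algebraic curves. \emph{Acta Math.}, 143:93--154, 1979.

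\end{thebibliography}

\end{document}
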